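# Isoperimetric Inequalities for Torelli Groups

Claude

*Autonomous unpublished manuscript*

The Torelli group of a surface consists of the mapping classes acting trivially on homology. The full mapping class group is automatic [Mo1], so its relations and higher-dimensional cycles can be filled efficiently. This does not pass to the Torelli group in any evident way, since that subgroup has infinite index and is exponentially distorted [BFP]. Johnson showed that it is finitely generated in genus $g\ge3$ [J]. After work of Minahan and Putman in degree two [MP], Gaifullin showed that its homology is finitely generated in degrees up to $g-2$ [G1]. No isoperimetric inequality appears to be known, and even the existence of a finite presentation is described as open in [G2].

In this paper we show that Torelli groups of large genus satisfy polynomial isoperimetric inequalities, in a range of dimensions tending to infinity with the genus. The starting point is the method of [H1] and [HT]: realize curve systems as level sets, and use the convexity of a space of functions to contract families of them.

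Here are the definitions. A group has *type $F_d$* if it has a classifying space with finite $d$-skeleton. The *mass* of an integral cellular chain is the sum of the absolute values of its coefficients. In a finite presentation, the *area* of a word representing the identity is the least number of conjugates of relators and their inverses needed to express it. The *Dehn function* gives the largest area of such a word of length at most $n$.

**Definition.** A group has *polynomial fillings through degree $d$* if it has type $F_{d+1}$, its Dehn function is bounded by a polynomial, and there is a constant $C$ such that, in the universal cover of a classifying space with finite $(d+1)$-skeleton, every $k$-cycle of mass $n$ with $1\le k\le d$ bounds a chain of mass at most $Cn^C$.

**Theorem.** *For each $d\ge1$ there is a number $g(d)$ such that the Torelli group of a closed orientable surface of genus $g\ge g(d)$, with at most one marked point, has polynomial fillings through degree $d$.*

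In particular the Dehn function is polynomially bounded in all large genera. It is at least quadratic since the group contains $\mathbb Z^2$. We do not determine the exponents, nor an explicit $g(d)$. Some restriction on the genus is needed, as the homology in degree $2g-3$ is not finitely generated in the closed case (see [G1]).

**Example.** For a suitable mapping class $\gamma$ and Torelli element $x$, the conjugate $\gamma^nx\gamma^{-n}$ has length $O(n)$ in the mapping class group but exponential length in the Torelli group [BFP]. The reason is that $\gamma^n$ acts on homology by an exponentially large matrix. We shall therefore need fillings that avoid such matrices.

PROOF OF THE THEOREM. There are three stages. Convexity first gives a contractible complex of homologous curves. Next this complex yields classifying spaces with finite skeleta. Finally we find fillings in the mapping class group along which the action on homology stays small, and transfer them to the Torelli group at polynomial cost.

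The first stage uses circle-valued functions, as in [H2]; related complexes occur in [BBM] and [Hae]. Its conclusion is a stable homotopy version of Minahan's acyclicity theorem [Mi]. We begin with a way of moving handles.

(∗) Suppose finitely many transverse circles miss a subsurface $D$ bounded by a single circle. Run an arc from $\partial D$ to any chosen point, crossing the circles one at a time. Push each circle it meets, in turn, back along the arc and over $D$. Each push replaces a circle by a homologous one which can be isotoped off it, divides the boundary of the surface in the same way, and still misses the circles it missed before. So in the complexes of circles below, $D$ can be moved to any position relative to the given circles at the price of a homotopy.

A *cobordism* will be an oriented surface $R$ without closed components whose finitely many boundary circles are labelled lower, upper, or free. If $R$ is connected and has both lower and upper circles, let $\mathcal S(R)$ be the complex of isotopy classes of disjoint circles, each separating all the lower circles from all the upper ones. Boundary-parallel circles are allowed. The use of arcs in the next proof follows [L].

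**Lemma 1.** *If such an $R$ has a single end, of infinite genus, then $\mathcal S(R)$ is contractible.*

PROOF. The complex is nonempty. We show it is $k$-connected by induction on $k$, and then on the number $\ell$ of lower circles. If $\ell=1$, the lower circle is a cone point.

Otherwise choose points on two lower circles. Let $\mathcal B(R)$ be the complex of systems of arcs joining these points and having connected complement. For a compact surface of genus $g$ this complex is $(2g-2)$-connected [Har], so in infinite genus it is contractible. Cutting along a simplex $\alpha$ and labelling the new boundary lower gives a cobordism $R_\alpha$, and $\mathcal S(R_\alpha)$ is the subcomplex of circles missing $\alpha$. By induction it is $(k-\dim\alpha)$-connected, since $R_\alpha$ has $\ell-1$ lower circles when $\alpha$ is a vertex. Hence
$$Z=\bigcup_\alpha\mathcal S(R_\alpha)\times\alpha$$
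has a $(k+1)$-connected projection to $\mathcal B(R)$, and $Z$ is $k$-connected.

Let $\psi:S^k\to\mathcal S(R)$ be simplicial. By (∗) we may assume the end lies below every circle in its image. For a simplex $\sigma$ of $S^k$, let $A_\sigma$ be the part of $R$ below all circles of $\psi(\sigma)$. The subcomplexes $\mathcal B(A_\sigma)\subset\mathcal B(R)$ are contractible, so $\bigcup\sigma\times\mathcal B(A_\sigma)$ projects to $S^k$ by a homotopy equivalence. This union maps to $Z$. Thus $\psi$ factors through $Z$ up to homotopy. ∎

Give compact surfaces negatively curved metrics with geodesic boundary, hyperbolic outside small disks. To *insert a handle*, cut two short slits of equal length in a small hyperbolic disk, glue them crosswise, and round off the two cone points of angle $4\pi$. The curvature stays negative and geodesics missing the disk are unaffected.

For a compact cobordism $R$, consider subsurfaces $A$ with geodesic boundary, including $\emptyset$ and $R$. The *cut* of $A$ consists of its frontier circles in the interior of $R$, the lower circles not in $A$, and the upper circles in $A$. Let $n(A)$ be the number of circles in the cut, and let $\mathcal A_j(R)$ be the order complex of the $A$ with $n(A)\le j$. We also allow $R$ to have annular components with one lower and one upper circle. These offer no choice for $A$ and each adds one to $n(A)$. The least value of $n$ is the number $m(R)$ of components having both lower and upper circles.

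If $A\subset A'$, the *slab* between them is the closure of $A'-A$, together with an annulus for each circle common to the two cuts. It is a cobordism from one cut to the other. Its subsurfaces correspond to those between $A$ and $A'$, with the same values of $n$.

**Lemma 2.** *If $j\ge m(R)$, any simplicial map from a finite complex to $\mathcal A_j(R)$ becomes nullhomotopic after inserting handles. The handles can be kept off any given finite set of geodesic arcs and circles.*

PROOF. Suppose $j=m(R)$. Apart from contractible factors, $\mathcal A_j(R)$ is the product of the complexes $\mathcal S(R_i)$ for the nonannular components having both lower and upper circles. Replace a small disk in each $R_i$ by an end of infinite genus and apply Lemma 1. The nullhomotopies use only finitely many handles, after which the ends can be capped off.

For $j>m(R)$ we use induction on $j$, for all $R$ at once. Call a simplex of the domain *bad* if all its vertices have $n=j$, and take a maximal bad simplex $\sigma$. Its image divides $R$ into slabs $R'$, and its link maps to the join of the complexes $\mathcal A_{j-1}(R')$.

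Some slab has $m(R')<j$. Otherwise, the $j$ circles of each cut would lie in distinct components of each adjacent slab, all running from bottom to top. Stacking the slabs would then give $m(R)=j$.

Apply the induction hypothesis to this slab, avoiding all circles in use. The map of the link then extends to a map of a triangulated cone $T$ into the join. Replace $\sigma*\operatorname{link}(\sigma)$ by $\partial\sigma*T$. This changes the domain by a homotopy equivalence compatible with the maps, and reduces the number of bad simplices. Eventually we have a map to $\mathcal A_{j-1}(R)$, and induction applies again. ∎

Let $\Sigma_1\subset\Sigma_2\subset\cdots$ be compact surfaces, with $\Sigma_g$ of genus $g$ and having one boundary circle, and let $\Sigma_\infty$ be their union. For a primitive homology class $x$, let $C_x(\Sigma)$ be the complex of isotopy classes of disjoint circles, each representing $x$.

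**Lemma 3.** *The complex $C_x(\Sigma_\infty)$ is contractible.*

PROOF. Take a simplicial map $\psi:S^k\to C_x(\Sigma_g)$. Let $\widetilde\Sigma$ be the infinite cyclic cover of $\Sigma_g$ dual to $x$, with deck generator $\tau$. A *half* is a subsurface $A\subset\widetilde\Sigma$ cut out by finitely many closed geodesics, containing the negative end but not the positive one, and satisfying $A\subset\tau A$.

Let $\mathcal K$ have the $\tau$-orbits of halves as vertices, with a simplex for each set of orbits whose union is totally ordered by inclusion. Let $\mathcal K_j$ be spanned by the halves with at most $j$ frontier circles. Then $\mathcal K_1=C_x(\Sigma_g)$.

Consider the smooth functions $f:\widetilde\Sigma\to\mathbb R$ that satisfy $f\tau=f+1$ and are locally constant on the boundary. They form a convex set. If $t$ is a regular value not taken on the boundary, then $\{f\le t\}$ determines a half: discard the components whose fundamental groups have cyclic image, and straighten the rest to their convex cores. This operation respects inclusions, so the halves produced by one function span a simplex. Producing a given half is an open condition on $f$.

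For each geodesic $v$ in the image of $\psi$, choose $f_v$ rising by one across a thin collar of each lift of $v$ and locally constant elsewhere. Interpolate linearly over the simplices of $S^k$. The function at each point produces every vertex having positive barycentric coordinate there.

By convexity this family extends over the ball. A partition of unity subordinate to the open conditions above gives a map $D^{k+1}\to\mathcal K$, whose boundary is linearly homotopic to $\psi$. So $\psi$ extends to a simplicial map of a ball into some $\mathcal K_j$.

If $j>1$, remove bad simplices as in Lemma 2, inserting handles equivariantly. The link of a simplex is again a join, over the slabs in one period. Some slab has $m<j$, since otherwise $\widetilde\Sigma$ would have $j$ components, whereas $x$ is primitive. In the end $\psi$ is nullhomotopic in $C_x(\Sigma')$, where $\Sigma'$ is $\Sigma_g$ with handles inserted off the original circles. By (∗) we can move these handles into a collar of the boundary. Thus $\psi$ is nullhomotopic in some $C_x(\Sigma_{g'})$. ∎

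We come to the second stage. Write $\Gamma_g$ and $I_g$ for the mapping class group and Torelli group of $\Sigma_g$, and put $Q_g=\Gamma_g/I_g=\mathrm{Sp}_{2g}(\mathbb Z)$ and $I_\infty=\bigcup I_g$. Both $\Gamma_g$ and $Q_g$ have type $F_d$ for all $d$, by [Mo1], [E], and [BS]. Our aim is:

(∗∗) For each $d$, the group $I_g$ has type $F_d$ for all large $g$.

The case $d=1$ is [J], so let $d\ge2$ and assume the case $d-1$. The idea of combining homologous curves with bounded generation of $Q_g$ is taken from [G1]. Here $Q_g$ will act only up to errors, and most of the work is in controlling them.

For a group $N$ of type $F_{d-1}$, choose a classifying space $B$ with one vertex and finite $(d-1)$-skeleton $X$, and set
$$K=\ker(\pi_{d-1}X\to\pi_{d-1}B).$$
A *submodule* of $K$ is a subgroup invariant under $\pi_1X$. We write sums of submodules additively even when $d=2$. Then $N$ has type $F_d$ if $K$ is finitely generated as a submodule.

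Given a homomorphism $N\to M$, call a submodule *$M$-bounded* if the map $X\to BM$ factors up to homotopy through a finite complex in which the submodule dies. For $M=N$ we just say *bounded*; this means contained in a finitely generated submodule. Write $K_g$ for $K$ when $N=I_g$. Being $I_\infty$-bounded is the same as being $I_{g'}$-bounded for some $g'$.

A cellular map of classifying spaces induces an *operator* on submodules, which preserves sums. For $q\in Q_g$ choose a cellular self-map $[q]$ of $B$ realizing its outer action on $I_g$. For a word $w$, let $[w]$ be the corresponding composite. A homotopy defined on $X$ meets only finitely many cells, so homotopic maps induce operators that agree modulo a bounded submodule.

**Lemma 4.** *For any finite generating set $S$ of $Q_g$, there is a bounded $L_0$ with $K_g=\sum_w[w]L_0$, the sum being over words in $S^{\pm1}$.*

PROOF. Let $L$ range over the sums of this form. They form a directed family with union $K_g$. Put $V=K_g/L$. Let $\widehat N$ be $I_g$ if $d>2$ and $\pi_1X/L$ if $d=2$.

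For large $L$ the maps $[s]$ give an action of the free group $F(S)$ on $\widehat N$, and of $\widehat N\rtimes F(S)$ on $V$. For each of the finitely many relators $r$ of $Q_g$, we may also assume there is $n_r\in\widehat N$ such that $rn_r^{-1}$ is trivial in $\Gamma_g$ and acts trivially on $\widehat N$ and $V$. Let $\widehat\Gamma$ be the quotient of the semidirect product by these elements.

If $d>2$ then $\widehat\Gamma=\Gamma_g$. If $d=2$ the groups $\widehat\Gamma$ have the finitely presented direct limit $\Gamma_g$, so again $\widehat\Gamma=\Gamma_g$ for large $L$. Then $V$ lies in the normal closure of the $rn_r^{-1}$, and so is central in $\widehat N$. In either case $V$ is a $\Gamma_g$-module.

Assigning to each $d$-cell of $B$ its attaching map gives a class in $H^d(I_g;V)$, which is $Q_g$-invariant by naturality. The modules $V$ have direct limit zero and $X$ is finite, so $\varinjlim H^j(I_g;V)=0$ for $j<d$. The cohomology of $Q_g$ and $\Gamma_g$ commutes with direct limits. The Hochschild–Serre spectral sequence therefore gives
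$$\varinjlim H^d(I_g;V)^{Q_g}=\varinjlim H^d(\Gamma_g;V)=0.$$
So for some $L$ our cocycle is a coboundary, and its values lie in a finitely generated submodule. These values generate $V$. Adding finitely many elements to $L_0$ now makes $V$ zero. ∎

In the following discussion, *small* means either bounded throughout or $I_\infty$-bounded throughout. A family of operators $f_j$ is *uniform* if $\sum_jf_jL$ is small whenever $L$ is. Two families are *close*, written $f_j\approx f'_j$, if there is one small $E$ with
$$f_jL+E=f'_jL+E\qquad\text{for all $j$ and $L$.}$$
Closeness is preserved by composing on the right with any family, and on the left with a uniform family.

We shall repeatedly use the following *rewriting principle*. Suppose a family of words is transformed by any number of substitutions from a fixed finite list of relations, and the prefixes preceding the substitutions form a uniform family. Then the resulting family is close to the original one. Indeed, each error is the image under a prefix of one fixed bounded submodule.

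Call a finitely generated subgroup $P\subset Q_g$ *tame* if all words in its generators and their inverses form a uniform family. We need three facts.

(1) Tameness is independent of the generators, and passes to conjugates and finitely generated subgroups. To see this, substitute for letters from left to right. If $P$ is tame and finitely presented, words with equal values are close, by inserting and deleting relators. Choosing a word for each $p\in P$ then gives a uniform family $\rho_p$, unique up to closeness, with $\rho_p\rho_{p'}\approx\rho_{pp'}$.

(2) If $P_1$ and $P_2$ are tame and $P_1$ normalizes $P_2$, then $P_1P_2$ is tame. Move the letters of $P_1$ to the left, starting with the leftmost. Every prefix that occurs is a word in $P_1$ followed by a word in $P_2$.

(3) If operators $f_p$, $p\in P$, satisfy $f_p[s]\approx f_{ps}$ for each generator or inverse generator $s$, then $f_1[w]\approx f_{\bar w}$, where $\bar w$ is the value of $w$. This follows by absorbing the letters of $w$ one at a time, always modulo the same submodule.

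**Lemma 5.** *For every large $h$, the whole of $K_h$ is $I_\infty$-bounded.*

PROOF. Work in genus $g=2h$, with small meaning $I_\infty$-bounded. First we show that the transvection $t=t_x$ along a primitive class generates a tame group.

Let $G$ be the preimage of $\langle t\rangle$ in $\bigcup\Gamma_{g'}$. It acts on $C_x(\Sigma_\infty)$. The circles of a simplex $\sigma$ are linearly ordered, starting from the region containing the end, so its stabilizer fixes each of them. The twist about one of them is therefore central in the stabilizer, which splits as $(I_\infty)_\sigma\times\mathbb Z$.

By Lemma 3 and the rebuilding construction of [Ge, §6.1], $G$ has a classifying space assembled from pieces $B_\sigma\times S^1\times\sigma$. It is exhausted by finite subcomplexes assembled from pieces $B'_\sigma\times S^1\times\sigma$ with $B'_\sigma$ finite, as one sees by choosing the $B'_\sigma$ in order of decreasing $\dim\sigma$. In the infinite cyclic cover each $S^1$ becomes a line. Thus $BI_\infty$ is exhausted by $t$-invariant subspaces $E$ of finite homotopy type.

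Let $\lambda:X\to BI_\infty$ be the natural map and let $L$ be small. Choose $E$ containing $\lambda(X)$ so that $L$ dies in $E$ and $t^{\pm1}\lambda\simeq\lambda[t^{\pm1}]$ in $E$. The kernel of $K_g\to\pi_{d-1}E$ is small, contains $L$, and is invariant under $[t^{\pm1}]$. So $\langle t\rangle$ is tame.

Let $a_i,b_i$ be the standard symplectic basis. For $v=a_g$ or $b_g$, let $U_v$ be the Heisenberg group of elements fixing $v$ and acting trivially on $v^\perp/v$. It is generated by $t_v$ and the elements $t_{v+y}t_y^{-1}$, with $y$ in a basis of $H_1(\Sigma_{g-1})$. Each of these is a product of commuting transvections, and $U_v/\langle t_v\rangle$ is abelian. Hence $U_v$ is tame by (1) and (2).

The two groups $U_v$ generate $Q_g$. Indeed, the subgroup they generate is normalized by $Q_{g-1}$ and generates $Q_g$ together with it. So it is normal, and it contains a primitive transvection.

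By Tavgen's theorem [T], in the form stated in [G1], there are primitive transvections with $Q_h=\langle t_1\rangle\cdots\langle t_b\rangle$. Choose a word $\nu(q)$ of this form for each $q\in Q_h$, with $\nu(1)$ empty. The words consisting of at most $2b+1$ powers of the $t_i$ form a uniform family $W$, closed under taking prefixes. Let $z$ range over the words of $W$ with value $1$.

We now imitate the proof that $K_2$ is central in the Steinberg group [Mil]. Move a fixed word $u$ in $U_v$ leftward across $z$, using the fact that $Q_h$ normalizes $U_v$. The prefixes are words of $W$ followed by words of $U_v$. The word that emerges has the same value as $u$. Hence $[z][u]\approx[u][z]$, and it follows that $[z][q]\approx[q][z]$ for each fixed $q\in Q_g$.

Let $\iota$ be the operator induced by $I_h\to I_g$. Choose $q_0\in Q_g$ represented by a mapping class carrying $\Sigma_h$ off itself. Disjointness of supports gives $[t_i^{\pm1}][q_0]\iota\approx[q_0]\iota$. Deleting the letters of $z$ from the right, we get
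$$[q_0][z]\iota\approx[z][q_0]\iota\approx[q_0]\iota.$$
Thus $[z]\iota\approx\iota$.

Take $z=\nu(qs)^{-1}\nu(q)s$ with $s=t_i^{\pm1}$. Since $\iota[s]\approx[s]\iota$, the uniform family $f_q=[\nu(q)]\iota$ satisfies $f_q[s]\approx f_{qs}$. By (3), the operators $\iota[w]$ form a uniform family. Lemma 4 now shows that $\iota K_h$ is small. ∎

From now on small means bounded.

**Lemma 6.** *For all large $g$, the subgroup $Q_{11}\subset Q_g$ is tame.*

PROOF. Let $Y_m$ have as vertices the isotopy classes of embeddings in $\Sigma_m$ of a one-holed torus, tethered by an arc to a fixed boundary interval, with homology orthogonal to $H_1(\Sigma_{11})$. Simplices are disjoint systems. Putman [P] shows that $Y_m$ is $(m-47)/24$-connected.

The stabilizer in $I_m$ of a $p$-simplex is the Torelli group of its complement, a copy of $I_{m-p-1}$. The identification can be chosen to respect $H_1(\Sigma_{11})$. In particular every element of $Q_{11}$ lifts to a mapping class fixing the simplex.

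Choose $h$ so that, for $m\ge h$, the complex $Y_m$ is $(d-1)$-connected and $I_{m-d-1}$ has type $F_{d-1}$. By Lemma 5, $K_h$ is $I_g$-bounded for all large $g$. Fix such a $g$. Being $I_g$-bounded does not depend on the embedding $\Sigma_m\subset\Sigma_g$, since any two embeddings differ by a homeomorphism.

We prove the following by induction for $h\le m\le g$: for any choice of classifying space and of maps $[s]$ for a finite symmetric generating set of $Q_{11}$, each bounded $L\subset K_m$ lies in an invariant $I_g$-bounded submodule. The case $m=h$ is clear, and the case $m=g$ is the lemma.

Form the homotopy quotient of the $d$-skeleton of $Y_m$ by $I_m$. Its map to $BI_m$ is $d$-connected. The group $Q_{11}$ acts on it, preserving the part over each cell of $Y_m/I_m$. Hence over some finite connected subcomplex we have an invariant space $E$ and a lift $\lambda:X\to E$ of the inclusion $X\subset BI_m$, such that $\lambda$ kills $L$ and $s\lambda\simeq\lambda[s]$.

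Rebuild $E$ from classifying spaces of the stabilizers [Ge, §6.1]. Then its $(d-1)$-skeleton is finite, and all but finitely many of its $d$-cells lie in the finitely many vertex spaces $B_v$. Call the remaining $d$-cells *outer*. We may take $\lambda$ cellular, and represent each $s$ by a cellular map preserving every $B_v$.

Choose a finite subcomplex $E_0$ containing the $(d-1)$-skeleton, the outer cells, their images under the generators $s$, and the homotopies just mentioned, including those killing $L$. By induction, the attaching maps of the $d$-cells of $E_0\cap B_v$ lie in an invariant $I_g$-bounded submodule $L_v$.

Let $J\subset\pi_{d-1}(E^{(d-1)})$ be the submodule generated by the $L_v$ and the attaching maps of the outer cells. It is invariant, because the $L_v$ are invariant and the outer cells map into $E_0$. It also dies in a finite subcomplex of $BI_g$. So $\lambda_*^{-1}J\cap K_m$ is invariant, is $I_g$-bounded, and contains $L$. ∎

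To finish (∗∗), we show that if $Q_{n-1}$ is tame and $12\le n\le g$, then $Q_n$ is tame. Let $P_i\subset Q_n$ fix $a_i$ and $b_i$, for $i=1,2,3$. These are conjugates of $Q_{n-1}$, so they are tame. We claim that for any set $J$, the product $Q_n^J$ is the amalgam of the three groups $P_i^J$ along their pairwise intersections.

The coset complex of these subgroups has vertices $(i,\omega)$, where $\omega$ is a $J$-indexed family of hyperbolic pairs in $\mathbb Z^{2n}$. Vertices of different types span a simplex when they are orthogonal in each coordinate. Six hyperbolic pairs lie in a symplectic summand of genus at most $11$, since each vector after the first pair adds at most one to the genus. So any six families have a common orthogonal family.

It follows that the complex and its vertex links are connected, and every loop can be pushed off the vertices of type 3. A remaining loop of length at most six is coned off by a vertex of type 3. In a longer loop, any four consecutive edges can be replaced by two, across such a hexagon. The complex is thus simply connected, which proves the claim by [BH, II.12].

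By (1), each $P_i^J$ maps homomorphically to the monoid of closeness classes of uniform $J$-indexed families, and these maps agree on intersections. They therefore extend to $Q_n^J$. Take $J=Q_n$ and factor the identity function as
$$q=p_1(q)\cdots p_b(q),$$
where each $p_k$ has values in one $P_i$. The operators $f_q=\rho_{p_1(q)}\cdots\rho_{p_b(q)}$ form a uniform family.

For a generator $s$ in some $P_i$, the function $q\mapsto qs$ has the two factorizations $p_1(q)\cdots p_b(q)s$ and $p_1(qs)\cdots p_b(qs)$. Hence $f_q[s]\approx f_{qs}$. Since $f_1$ is close to the identity, (3) shows that $Q_n$ is tame.

Thus $Q_g$ is tame, and $K_g$ is bounded by Lemma 4. This proves (∗∗).

It remains to make the estimates. Let $\Gamma$ and $N$ be the mapping class group and Torelli group of the closed surface with one marked point, and let $Q=Q_g$. Since $N$ is the quotient of $I_g$ by a central $\mathbb Z$, it has type $F_{d+1}$ for large $g$ [Ge, §7.2]. Fix such a $g\ge d+3$. The letter $C$ will denote constants depending on $g$, $d$, and fixed choices.

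Let $\|q\|$ be the larger of $2$ and the operator norm of $q\in Q$. The *norm* of a mapping class is that of its image in $Q$.

We use Mosher's combing [Mo1]. Fix an ideal triangulation $\delta_0$, with its arcs ordered and oriented. Given another triangulation, take the first arc of $\delta_0$ not belonging to it, flip the first arc that this one crosses, and repeat until $\delta_0$ is reached. The normal forms of Mosher's automatic structure on $\Gamma$ follow these paths within bounded distance. They have linearly bounded length, and those of adjacent elements stay a bounded distance apart.

**Lemma 7.** *If $\gamma\in N$ has length at most $m$ in the generators of $N$, then every element along its combing path has norm at most $Cm$.*

PROOF. Lift a Riemannian metric to the universal abelian cover of the closed surface. For an arc in minimal position with $\delta_0$, choose a lift, and define its *reach* to be the diameter of the union of the lifted arcs of $\delta_0$ that it crosses. The homology class of an arc of reach $r$ has norm at most $C(r+1)$.

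A generator of $N$ lifts to a homeomorphism commuting with the deck group, so the lift moves points a bounded distance. Tightening an arc only removes crossings. Hence the arcs of $\gamma\delta_0$ have reach at most $Cm$.

A combing flip does not increase the maximum reach. To see this, use geodesic arcs in the universal cover of the punctured surface. The base arc $e$ leaves an ideal vertex $p$ and crosses the arc to be flipped, entering a triangle with opposite vertex $p'$. The new arc is $pp'$. If $e$ ends at $p'$, the new arc belongs to $\delta_0$. Otherwise $e$ leaves this triangle at a point $y$ on a side $a$ ending at $p'$. Any base arc crossing $pp'$ enters the triangle $pyp'$ and cannot cross $e$, so it crosses $a$. Thus the reach of $pp'$ is at most that of $a$.

All arcs along the path therefore have homology classes of norm at most $Cm$. The lemma follows because there are finitely many orbits of triangulations, and the arcs of each generate homology. ∎

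Three results about $Q$ will be needed.

(a) The word length of $q$ is at most $C\log\|q\|$ [LMR].

(b) The Dehn function of $Q$ is quadratic [LY]. Consequently a trivial word of length $\ell$ can be reduced to the empty word through words of length at most $C\ell$, by inserting and deleting words from a fixed finite list of trivial words [GR].

(c) For $1\le j\le g-2$, a $j$-cycle of mass $V$ in the universal cover of a classifying space for $Q$ with finite skeleta bounds a chain of mass at most $CV^{(j+1)/j}$ [LY].

A filling $T$ of least mass in (c) lies within distance $CV^{1/j}$ of the cycle. For this standard estimate, let $v(r)$ be the mass of the part of $T$ within distance $r$ of one of its cells. This part is a least filling of its own boundary. So until the ball nears the cycle, we have
$$v(r)\le C\big(v(r+C)-v(r)\big)^{(j+1)/j},$$
which forces $v(r)^{1/(j+1)}$ to grow at least linearly.

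Starting with geodesic paths from the vertices, we can now construct a contracting chain homotopy inductively. It takes a $j$-cell at distance $r\ge1$ to a chain of mass at most $Cr^{j+1}$ within radius $Cr$. Together with (a) this gives:

(d) For $1\le j\le d+1$, a $j$-cycle for $Q$ of mass at most $m$, supported on elements of norm at most $m$, has a filling with mass and norms at most $m^C$.

Choose a finite presentation of $N$ with generating set $A$, and let $C_*$ be the chain complex of the universal cover of a classifying space with finite $(d+1)$-skeleton. The *size* of a chain in $C_*$ is its mass plus the largest word length in its support.

Choose generators $s$ of $Q$ and lifts $\tilde s\in\Gamma$. For each letter $s^{\pm1}$, choose an endomorphism of the free group $F(A)$ and a chain map of $C_*$, both compatible with conjugation by $\tilde s^{\pm1}$. For a word $u$, write $\varphi_u$ for either composite, and $\tilde u$ for the product of the lifts.

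**Lemma 8.** *Suppose $u$ and $u'$ have length at most $\ell$ and the same value in $Q$. Then $\tilde u\tilde u'^{-1}$ is represented by a word $c\in F(A)$ of length at most $e^{C\ell}$ with the following properties. For $x\in A$, the relation $\varphi_u(x)=c\,\varphi_{u'}(x)c^{-1}$ has area at most $e^{C\ell}$. For a cycle $z$ of degree at most $d$, the cycle $\varphi_uz-c\,\varphi_{u'}z$ bounds a chain of size at most $e^{C\ell}\operatorname{size}(z)$.*

PROOF. Each $\varphi_s$ multiplies lengths, areas, and sizes by at most a constant. Let $r$ be a word from the list in (b), and choose a word $n_r$ representing $\tilde r\in N$. The relation $\varphi_r(y)=n_ryn_r^{-1}$ has area at most $C|y|$. On $C_*$, the map $\varphi_r$ is homotopic to multiplication by $n_r$, by a semilinear homotopy multiplying sizes by at most a constant.

This proves the lemma for a pair $u=vrv'$, $u'=vv'$, with $c=\varphi_v(n_r)$. By (b), a general pair is joined by such steps through words of length at most $C\ell$. We may assume no word repeats, so there are at most $e^{C\ell}$ steps. Compose the resulting words and homotopies. ∎

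Choose a shortest word $\nu(q)$ for each $q\in Q$. Let $\sigma(q)\in\Gamma$ be its lift and put $\Phi_q=\varphi_{\nu(q)}$. By (a), $\Phi_q$ multiplies lengths, areas, and sizes by at most $\|q\|^C$. Lemma 8 applied to $\nu(q)s$ and $\nu(qs)$ gives a word $c(q,s)$ representing $\sigma(q)\tilde s\sigma(qs)^{-1}$, with all bounds at most $\|q\|^C$.

Define the size of $n\sigma(q)\in\Gamma$, where $n\in N$, to be $|n|+\|q\|$. Writing the element as $\sigma(q)n'$ instead changes its size only polynomially. Right multiplication by a generator adds at most $\|q\|^C$ to the size. So by Lemma 7, the combing path of an element of length $m$ in $N$ consists of elements of size polynomial in $m$.

For $G=N$, $\Gamma$, or $Q$, let $\mathcal PG$ be the right $G$-module of sequences $(x_m)$ in $\mathbb ZG$ whose masses and sizes grow at most polynomially in $m$. For $Q$ we take the size of $q$ to be $\|q\|$. In positive degrees $k$ where the $(k+1)$-skeleton is finite, $H_k(G;\mathcal PG)$ vanishes exactly when $k$-cycles have fillings of polynomially bounded size. For the less immediate direction, take for each $m$ the hardest cycle of size at most $m$. In particular (d) says
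$$H_j(Q;\mathcal PQ)=0\qquad(1\le j\le d+1).$$

We prove $H_k(N;\mathcal PN)=0$ for $1\le k\le d$ by induction on $k$. Put $M=H_k(N;\mathcal P\Gamma)$ and consider the natural maps
$$H_k(N;\mathcal PN)\longrightarrow M_Q\longrightarrow H_k(\Gamma;\mathcal P\Gamma).$$
It suffices to show that both maps are injective and their composite is zero.

The composite is zero by Lemma 7. Coning along the combing, as in [E, §10.2], fills a cycle of size $m$ coming from $N$ by a chain of mass at most $Cm^2$. This chain lies within bounded distance of the combing paths of the elements of $N$ in the support, so it has polynomial size.

For the second map, a chain of $\mathcal P\Gamma\otimes_NC_*$ is a sequence of sums $\sum_q\sigma(q)\otimes z_q$ of polynomial size. Filling each $z_q$ separately shows by induction that $H_j(N;\mathcal P\Gamma)=0$ for $0<j<k$. Similarly $H_0(N;\mathcal P\Gamma)=\mathcal PQ$. The Hochschild–Serre spectral sequence now exhibits the kernel of the second map as a quotient of $H_{k+1}(Q;\mathcal PQ)=0$.

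For the first map, the formula
$$\sum_q\sigma(q)\otimes z_q\longmapsto\sum_q\Phi_qz_q$$
defines a chain map in degrees at most $d+1$ that preserves polynomial size. It induces a retraction $M\to H_k(N;\mathcal PN)$. A generator $s$ acts on $M$ by sending $\sigma(q)\otimes z$ to $\sigma(q)\tilde s\otimes\varphi_{s^{-1}}z$. The retraction takes the latter to $c(q,s)\Phi_{qs}\varphi_{s^{-1}}z$. By Lemma 8, this differs from $\Phi_qz$ by the boundary of a chain of polynomial size. The retraction therefore factors through $M_Q$, and the first map is injective.

This completes the induction. A cycle of mass $n$ is a sum of at most $n$ connected cycles, each of which can be translated to have size at most $Cn$. So we have the required bounds on mass.

For the Dehn function one further argument is needed. Say that a relation is *cheap* if its area is at most polynomial in $m$. We first show that a trivial word $w\in F(A)$ of length at most $m$ commutes cheaply with every generator.

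Present $\Gamma$ by the generators $A$ and $\tilde s$, with three kinds of relators:

(i) the relators of $N$;

(ii) the words $\tilde sx\tilde s^{-1}\varphi_s(x)^{-1}$;

(iii) the words $\tilde rn_r^{-1}$, for relators $r$ of $Q$.

Rewrite edge paths in $\Gamma$ as words in $A$ as follows. At a vertex lying over $q$, replace the edge $x$ by $\Phi_q(x)$ and the edge $\tilde s$ by $c(q,s)$. This leaves $w$ unchanged.

Suppose $\|q\|\le Cm$. Relators (i) and (ii) based over $q$ become cheap relations, the latter by Lemma 8. Modulo (i) and (ii), each relator (iii) commutes with each $x\in A$, by a fixed diagram. So its rewritten form commutes cheaply with the words $\Phi_q(x)$. Cancelling letters shows that every generator $y$ is cheaply equal to $\Phi_q(\varphi_{\nu(q)^{-1}}y)$, a product of polynomially many of these words and their inverses. Hence every rewritten relator commutes cheaply with every generator.

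By Lemma 7, the combing fills $w$ in $\Gamma$ by a diagram of area at most $Cm^2$ whose vertices have norm at most $Cm$. Rewriting this diagram expresses $w$ as a product of polynomially many conjugates of rewritten relators, with conjugators of polynomial length. Thus $w$ commutes cheaply with the generators. It follows that any two trivial words of polynomial length commute cheaply.

Now use the polynomial filling of the 1-cycle defined by $w$. After multiplying $w$ by polynomially many conjugates of relators, we obtain a loop of polynomial length that crosses each edge of the Cayley graph of $N$ algebraically zero times. Choose a maximal tree in the image of this loop. The loop becomes a word of polynomial length in the resulting basic loops, with all exponent sums zero. The basic loops are trivial words of polynomial length, so they can be cheaply reordered and cancelled. Hence $w$ has polynomial area, and the theorem holds for $N$.

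Finally, the Torelli group of the unmarked surface is the quotient of $N$ by the surface group. An extension of finitely generated groups with nonelementary hyperbolic kernel has a quasi-isometric section [Mo2], so this quotient is a Lipschitz retract of $N$. It therefore has type $F_{d+1}$ [A]. Lifting a loop or cycle by the section, filling it in $N$, and projecting back gives the polynomial bounds. ∎
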